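\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LA}{\mathcal{A}}
\newcommand{\LC}{\mathcal{C}}
\newcommand{\LE}{\mathcal{E}}
\newcommand{\LG}{\mathcal{G}}
\newcommand{\LQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Piv}{\mathrm{Piv}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\cond}{\,|\,}

\title{The Percolation Line of the Planar Ising Model near the Critical Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
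\maketitle

\begin{abstract}
For the Ising model on $\Z^2$ at inverse temperature $\beta<\beta_c$, the $\oplus$ spins percolate when the magnetic field exceeds a positive threshold $h_c(\beta)$. We prove that $h_c(\beta)=(\beta_c-\beta)^{5/2+o(1)}$ as $\beta\uparrow\beta_c$. The exponent is not the usual scaling exponent $15/8$ of the field. It is the difference between the alternating four-arm exponent $21/8$ and the spin exponent $1/8$.

\noindent\textbf{Keywords:} Ising model, percolation, arm exponents, near-critical behavior.
\end{abstract}

\section{Introduction}

In the Ising model on $\Z^2$, a configuration of spins $\sigma_x\in\{\ominus,\oplus\}=\{-1,+1\}$ has weight
\[\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x\Big).\]
For $\beta<\beta_c=\frac12\log(1+\sqrt2)$ there is a unique infinite-volume measure $\mu_{\beta,h}$. We study the threshold
\[h_c(\beta)=\inf\{h:\ \mu_{\beta,h}[\text{there is an infinite nearest-neighbor path of }\oplus]>0\}.\]
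Higuchi \cite{Hig1,Hig2} proved that $0<h_c(\beta)<\infty$ and that the transition at $h_c(\beta)$ is sharp. The graph of $h_c$ is the boundary of the percolating phase at high temperature. In this paper we determine how it enters the critical point $(\beta_c,0)$.

The correlation length is of order $L=(\beta_c-\beta)^{-1}$, and a field becomes visible at that length when $h\asymp L^{-15/8}$. This suggests the exponent $15/8$. The threshold is in fact much smaller.

\begin{theorem}\label{thm::main}
For the Ising model on the square lattice,
\begin{equation}
h_c(\beta)=(\beta_c-\beta)^{5/2+o(1)}\quad\text{as }\beta\uparrow\beta_c.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor::density}
The magnetization at the percolation threshold satisfies
\begin{equation}
\mu_{\beta,h_c(\beta)}[\sigma_0]=(\beta_c-\beta)^{3/4+o(1)}\quad\text{as }\beta\uparrow\beta_c.
\end{equation}
\end{corollary}

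\begin{remark}
A $\star$-path is a path that may also use diagonals of faces. Infinite $\star$-clusters of both signs coexist for $|h|<h_c(\beta)$, and do not coexist for $|h|>h_c(\beta)$ \cite{Hig1}. Theorem \ref{thm::main} therefore also gives the width of this coexistence region.
\end{remark}

The threshold is positive only because a path of $\oplus$ can be blocked by a $\star$-path of $\ominus$. A diagonal matters on large scales when four arms of alternating signs leave its face. Wu \cite{Wu} computed the exponent of this event from $\mathrm{SLE}_3$, and transferred it to the lattice by multiplying estimates over scales and gluing well-separated arms. Its value is
\[\alpha=21/8.\]
We use this exponent, and the same method of transfer, to weigh the diagonals against the field. In a box of side $L$, the diagonals shift crossing probabilities by about $L^{2-\alpha}$, and the field shifts them by about $hL^{2-1/8}$. The two effects balance at $h=L^{-(\alpha-1/8)}=L^{-5/2}$.

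The percolation transition takes place on scales far beyond $L$, where we have no scaling limit to work with. The proof shows that those scales contribute the same unknown factor to both effects, so that it cancels.

\smallbreak
\noindent\textbf{Relation to previous works.}
Sharpness at fixed $\beta<\beta_c$ is proved in \cite{Hig2,vdB}, and scaling relations at fixed $\beta$ in \cite{HTZ}. Arm exponents at $\beta_c$ are obtained in \cite{Wu,KSL}. Near-critical interfaces at zero field are studied in \cite{Feng}. We know of no earlier determination of the exponent of $h_c$, and of no earlier power-law lower bound on $h_c$.

Several ingredients are borrowed. The number $2-\alpha=-5/8$ is known in physics as an irrelevant exponent of Ising clusters \cite{BKN}. Comparing two partial derivatives is the method of Aizenman and Grimmett \cite{AG}. Interpolation through randomly colored face centers appears in Beffara's work on Bernoulli percolation \cite{Bef}. The homological observable on the torus is used in \cite{DKS}. The two-block recursion in Lemma \ref{lem::doubling} is that of Lubetzky and Sly \cite{LS}. Separation of arms goes back to Kesten \cite{Kes}; we use the flower domains of Duminil-Copin and Manolescu \cite{DM}, and a general treatment is given in \cite{GMM}.

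\smallbreak
\noindent\textbf{Outline.}
Section \ref{sec::pre} lists the results we quote and proves two comparison lemmas. Section \ref{sec::arms} extends the four-arm estimate to the near-critical model with random diagonals. Section \ref{sec::piv} expresses the effect of a diagonal and the effect of a spin through one pivotal probability. Section \ref{sec::proofs} proves Theorem \ref{thm::main} and Corollary \ref{cor::density}.

\section{Preliminaries}\label{sec::pre}

\noindent\textbf{Notations.} Distances are taken in the sup norm. We write $\Lambda_r$ for the vertices in the \emph{open} square $(-r,r)^2$, and $\partial\Lambda_r$ for the cycle of lattice points of norm $r$. A nearest-neighbor path of $\Z^2$ is called \emph{strong}. Set
\[L=(\beta_c-\beta)^{-1},\qquad \ell=\lfloor L/\log L\rfloor.\]
The letter $\eps$ denotes an arbitrarily small positive number, and $L$ is large in terms of $\eps$. Constants in $\lesssim$, $\gtrsim$ and $\asymp$ may depend on $\eps$. They never depend on the scales, or on the parameters $\beta,h,s,n$ of the model defined below.

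\subsection{Known results}

\begin{theorem}[\cite{Hig1,Hig2}; see also \cite{vdB}]\label{thm::higuchi}
Let $\beta<\beta_c$. If $h<h_c(\beta)$, the size of the strong $\oplus$ cluster of the origin has an exponential tail under $\mu_{\beta,h}$. If $h>h_c(\beta)$, the same holds for its $\ominus$ $\star$-cluster.
\end{theorem}

Let $\LA^{\rm str}(r,R)$ be the event that four disjoint strong paths of alternating signs join $\partial\Lambda_r$ to $\partial\Lambda_R$ in the annulus between them.

\begin{theorem}[{\cite[Theorem 1.2, Lemma 5.6]{Wu}; \cite[Theorem 1.1]{KSL}}]\label{thm::wu}
We have $\mu_{\beta_c,0}[\LA^{\rm str}(r,R)]=(r/R)^{\alpha+o(1)}$ as $R/r\to\infty$, uniformly in $r\ge4$. For a fixed large $r$, the probability changes by a bounded factor if the four arms are required to start from the middle halves of the four sides of $\partial\Lambda_r$.
\end{theorem}

An \emph{Ising loop} is an oriented non-crossing loop of dual edges with $\oplus$ on its left and $\ominus$ on its right. It is \emph{leftmost} if it follows a strong path of $\oplus$.

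\begin{theorem}[{\cite[Theorem 1]{BH}}]\label{thm::bh}
Consider the critical model in a square with $\oplus$ boundary conditions, and let the mesh tend to zero. The leftmost loops converge in law, as a collection of oriented curves, to nested $\mathrm{CLE}_3$. For each $\eta>0$, with probability tending to one, every Ising loop of diameter greater than $\eta$ is within $\eta$ of a leftmost loop, as an oriented curve.
\end{theorem}

The loops of $\mathrm{CLE}_3$ are simple and pairwise disjoint, and only finitely many exceed any given diameter.

\begin{theorem}[{\cite[Theorem 1.1]{DSS}}]\label{thm::dss}
For a ferromagnetic Ising model on a finite graph, let $\langle\cdot\rangle_g$ denote expectation with site-dependent field $g$. For any real-valued $g$, any $k$ with values in $[0,\infty]$, and any vertex $o$,
\[\langle\sigma_o\rangle_{g+k}-\langle\sigma_o\rangle_{g-k}\le\langle\sigma_o\rangle_k-\langle\sigma_o\rangle_{-k}.\]
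\end{theorem}

We also use the FKG and GHS inequalities, the Edwards--Sokal coupling, and the following classical estimates.
\begin{itemize}
\item For the critical FK-Ising model, primal and dual crossing probabilities of rectangles of bounded aspect ratio are bounded below, uniformly in the boundary conditions. The probability that $0$ is connected to $\partial\Lambda_r$ is of order $r^{-1/8}$ \cite{DHN}.
\item We have $\mu_{\beta,0}[\sigma_0\sigma_x]\lesssim\min\{|x|^{-1/4},e^{-c|x|/L}\}$, by the exact value of the correlation length \cite{MW} and monotonicity in $\beta$. Let $m(r)$ be the mean of $\sigma_0$ in $\Lambda_r$ with $\oplus$ boundary conditions and zero field. The Simon--Lieb inequality \cite{Lieb} and the first item give
\begin{equation}\label{eqn::m}
m(r)\lesssim\min\{r^{-1/8},\,re^{-cr/L}\}.
\end{equation}
\item The zero-field partition function $Z_N$ of the $N\times N$ torus satisfies \cite{FF}
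\begin{equation}\label{eqn::heat}
(\log Z_N)''(b)\lesssim N^2\log N\quad\text{for }|b-\beta_c|\le1/N.
\end{equation}
\end{itemize}

\subsection{The centered lattice}

Add a vertex at the center of every face and join it to the four corners. This produces a triangulation, and from now on paths are paths in this triangulation. Lattice points are colored by their spins. Each center is colored $\oplus$ with probability $s$ and $\ominus$ otherwise, independently of everything else.

When $s=0$, paths of $\oplus$ are strong paths and paths of $\ominus$ amount to $\star$-paths. When $s=1/2$ and $h=0$, the two colors are symmetric. Joining the midpoints of the two bichromatic edges in each bichromatic triangle gives disjoint simple curves, called \emph{interfaces}. We orient them with $\oplus$ on the left.

Let $\PP$ be the law of this coloring on the torus $(\Z/n\Z)^2$. Let $\PP_c$ be its law in the plane at $(\beta_c,0)$, with the same $s$. Unless stated otherwise,
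\begin{equation}\label{eqn::range}
0\le h\le L^{-2},\qquad 0\le s\le1,\qquad n\ge L^2.
\end{equation}
We sometimes add the Edwards--Sokal \emph{bonds}: given the spins, each edge of $\Z^2$ with equal spins is open with probability $1-e^{-2\beta}$.

\begin{lemma}\label{lem::mixing}
Let $\beta\le\beta_c$ and let $h$ be arbitrary. Consider the model on a torus, or in a finite region with arbitrary boundary conditions. Let $S,T$ be sets of vertices at distance at least $d\ge1$, with $\mathrm{diam}\,S\le Kd$. If $f,g\ge0$ depend on the colors in $S$ and in $T$ respectively, then
\[\E[fg]\asymp\E[f]\,\E[g],\]
with constants depending only on $K$.
\end{lemma}

\begin{proof}
The centers are independent, so we consider only spins. Let $Z(\xi,\tau)$ be the probability of seeing $\xi$ on $S$ and $\tau$ on $T$. The FKG lattice condition passes to marginals. Hence
\[\Phi(\xi,\tau)=\log\frac{Z(\xi,\tau)Z(\ominus,\ominus)}{Z(\xi,\ominus)Z(\ominus,\tau)}\]
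is increasing in both arguments, and $0\le\Phi\le 4J$, where $4J:=\Phi(\oplus,\oplus)$. Since $Z$ is a product function times $e^\Phi$, it suffices to bound $J$.

Contract $S$ and $T$ to two vertices, and regard the boundary conditions as fields. Given $\sigma_T=\pm1$, the mean of $\sigma_S$ is $\tanh(x\pm J)$ for some $x$. By changing the field at $S$ we can make $x=0$. Theorem \ref{thm::dss} then gives $\tanh J\le\phi$, where $\phi$ is the zero-field FK probability that $S$ is connected to $T$ in the contracted graph.

By monotonicity, we may bound $\phi$ at $\beta_c$ with all edges of the lattice present. Cover the points at distance $d/2$ from $S$ by $O(K^2)$ boxes of radius $d/20$. By the crossing estimates and FKG, with probability at least $c(K)$ each box is surrounded by a dual circuit within distance $d/10$ of it. This disconnects $S$ from $T$. For bounded $d$, we close all edges at $S$ instead. Thus $\phi\le1-c(K)$.
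\end{proof}

In particular, the probability of an event in $\Lambda_r$ changes by a bounded factor when the configuration outside $\Lambda_{2r}$ is prescribed. Up to constants, it is therefore the same in the plane and on any torus containing $\Lambda_{2r}$.

\begin{lemma}\label{lem::comparison}
If $\LE$ depends only on the colors and bonds in $\Lambda_{100\ell}$, then
\[\PP[\LE]\lesssim\PP_c[\LE]^{1-\eps}\quad\text{and}\quad\PP_c[\LE]\lesssim\PP[\LE]^{1-\eps}.\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem::mixing}, we may replace both measures by their versions on the torus of side $N=1000\ell$. Since $hN^2$ is bounded, we may also set $h=0$.

Write $\psi=\log Z_N$. The density of the spins at $\beta$ with respect to those at $\beta_c$ has $k$-th moment
\[\exp\big(\psi(\beta_c-k/L)-k\psi(\beta)+(k-1)\psi(\beta_c)\big)\le\exp(Ck^2L^{-2}N^2\log N),\]
by Taylor's formula and \eqref{eqn::heat}. This is bounded for each fixed $k$. Given the spins, the bonds are at most $2N^2$ independent variables whose parameters differ by $O(1/L)$. Their density has $k$-th moment at most $\exp(C_kN^2/L^2)$, which is also bounded. The same bounds hold with $\beta$ and $\beta_c$ exchanged. H\"older's inequality gives the result.
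\end{proof}

\begin{corollary}\label{cor::rsw}
Consider a rectangle in $\Lambda_{100\ell}$ with sides between $d$ and $Kd$, and condition on any colors at distance at least $d$ from it. For either color and either direction, a strong crossing has probability at least $c(K)>0$.
\end{corollary}

\begin{proof}
Under $\PP_c$ an FK crossing exists with probability bounded below, and it has either color with equal probability. Apply Lemmas \ref{lem::comparison} and \ref{lem::mixing}.
\end{proof}

\section{Four-Arm Estimates}\label{sec::arms}
\subsection{Definitions and Statements}

Let $\LA(r,R)$ be the event that four disjoint paths of alternating colors cross the annulus between $\partial\Lambda_r$ and $\partial\Lambda_R$. Equivalently, at least four pieces of interface cross it.

Let $f_0$ be the center $(1/2,1/2)$. Let $\LQ(R)$ be the event that the four corners of its face have alternating colors and are joined to $\partial\Lambda_R$ by disjoint monochromatic paths avoiding $f_0$. Set $q(R)=\PP[\LQ(R)]$.

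\begin{proposition}\label{prop::arms}
For $1\le r<R\le50\ell$,
\begin{align}
\PP[\LA(r,R)]&\lesssim(r/R)^{\alpha-\eps},\label{eqn::arms_upper}\\
q(R)&\gtrsim R^{-\alpha-\eps}.\label{eqn::arms_lower}
\end{align}
\end{proposition}

\subsection{Proof of Proposition \ref{prop::arms}}

By Lemma \ref{lem::comparison}, it suffices to prove both bounds for $\PP_c$, uniformly in $s$.

\begin{proof}[Proof of \eqref{eqn::arms_lower}]
Take four strong arms starting from the middle halves of the sides of $\partial\Lambda_{r_0}$, for a fixed large $r_0$. They can be extended to the corners of $f_0$ by prescribing the spins in $\Lambda_{r_0}$. This costs a constant factor, and Theorem \ref{thm::wu} gives the bound.
\end{proof}

\begin{proof}[Proof of \eqref{eqn::arms_upper}]
Let $\LA^*(r,R)$ be the event that $\LA(r,R)$ occurs for some coloring of the centers. We claim that, for fixed large $K$,
\begin{equation}\label{eqn::weak_strong}
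\PP_c\big[\LA^*(r,Kr)\setminus\LA^{\rm str}(2r,Kr/2)\big]\to0\quad\text{as }r\to\infty.
\end{equation}
By Lemma \ref{lem::mixing}, we may work in $\Lambda_{4Kr}$ with $\oplus$ boundary conditions. Rescale by $1/r$.

For every coloring of the centers, each macroscopic interface follows an Ising loop to within one lattice step. By Theorem \ref{thm::bh}, with probability tending to one, each macroscopic piece of interface in the annulus is uniformly close to a strong path of $\oplus$. This is a local property, so by Lemma \ref{lem::mixing} it also holds under $\ominus$ boundary conditions. Flipping all colors shows that each such piece is also close to a strong path of $\ominus$.

Couple the loops with their limit so that they converge almost surely. The limiting loops make finitely many crossings of the annulus with radii $5/4$ and $4K/5$. Inside a slightly smaller annulus, these crossings are at positive distance from one another.

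Suppose that $\LA^*(r,Kr)$ occurs, and take four consecutive interface crossings $\gamma_1,\dots,\gamma_4$. They run alternately inward and outward. For large $r$, a part of $\gamma_i$ is close to a limiting crossing $c_i$ with the same direction. So $c_1$ and $c_3$ differ from $c_2$ and $c_4$. If $c_1=c_3$, then $\gamma_2$ or $\gamma_4$ would be trapped between two curves following $c_1$, which is impossible. Likewise $c_2\ne c_4$. Strong paths of $\oplus$ near $c_1,c_3$ and of $\ominus$ near $c_2,c_4$ now realize $\LA^{\rm str}(2r,Kr/2)$. This proves \eqref{eqn::weak_strong}.

By Theorem \ref{thm::wu}, for large $K$ and $r\ge r_0(K)$ we obtain $\PP_c[\LA^*(r,Kr)]\le K^{-\alpha+\eps/2}$. Apply this to the annuli with radii $(2K)^jr$ and $K(2K)^jr$, for $j\ge0$. By Lemma \ref{lem::mixing}, each annulus contributes a factor at most $CK^{-\alpha+\eps/2}$, with $C$ independent of $K$. For large $K$ this is at most $(2K)^{-\alpha+\eps}$. The scales below $r_0(K)$ affect only the constant.
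\end{proof}

\section{Pivotal Estimates}\label{sec::piv}
\subsection{Definitions and Statements}

Let $H^{\oplus}$ and $H^{\ominus}$ be the subspaces of the first real homology group of the torus spanned by cycles of $\oplus$ and of $\ominus$. Our observable is the increasing function
\[F=\dim H^{\oplus}\in\{0,1,2\}.\]
The two subspaces are orthogonal complements for the intersection form. Indeed, if some interface is non-contractible, both equal the line spanned by its class. Otherwise, one color has full homology and the other has none. In particular,
\begin{equation}\label{eqn::duality}
\dim H^{\oplus}+\dim H^{\ominus}=2.
\end{equation}

Let $F_r^{\oplus}$ and $F_r^{\ominus}$ be the values of $F$ after recoloring $\Lambda_r$ with $\oplus$ and with $\ominus$. The event $\Piv(r)=\{F_r^{\oplus}\ne F_r^{\ominus}\}$ increases with $r$. It is measurable with respect to the $\sigma$-field $\LG_r$ generated by the colors outside $\Lambda_r$. Define $\Piv(f_0)$ in the same way, recoloring only $f_0$. Set
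\[p(r)=\PP[\Piv(r)],\qquad p_0=\PP[\Piv(f_0)],\qquad v(r)=\E[\Var(F\cond\LG_r)].\]
We have no estimate on $p(\ell)$ itself. It is the common factor in the next two propositions.

\begin{proposition}\label{prop::face}
We have $\ell^{-\alpha-\eps}p(\ell)\lesssim p_0\lesssim\ell^{-\alpha+\eps}p(\ell)$.
\end{proposition}

\begin{proposition}\label{prop::spin}
We have $\ell^{-1/8-\eps}p(\ell)\lesssim\Cov(\sigma_0,F)\lesssim\ell^{-1/8+\eps}p(\ell)+ne^{-cn/L}$.
\end{proposition}

\subsection{Changing the scale}

\begin{lemma}\label{lem::topology}
\begin{enumerate}
\item[(i)] $\Piv(r)$ occurs if and only if there are a path of $\oplus$ and a path of $\ominus$, both avoiding $\Lambda_r$, whose four endpoints alternate along $\partial\Lambda_r$. The same holds for $f_0$ and the four corners of its face.
\item[(ii)] If a contractible circuit of $\oplus$ surrounds $\Lambda_r$, then $F=F_r^{\oplus}$. The same holds for $\ominus$.
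\end{enumerate}
\end{lemma}

\begin{proof}
By orthogonality, $\Piv(r)$ occurs exactly when some cycle of $\oplus$ in the $\oplus$-filled configuration has nonzero intersection number with some cycle of $\ominus$ in the $\ominus$-filled one. Each cycle is homologous to a sum of cycles that visit $\Lambda_r$ at most once, so we may assume that both have this form. They can meet only in $\Lambda_r$. Their intersection number is therefore nonzero exactly when their entry and exit points alternate. This proves (i).

For (ii), a path of $\oplus$ entering the circuit can be rerouted along it without changing its homology class. The statement for $\ominus$ follows in the same way, using \eqref{eqn::duality}.
\end{proof}

The paths in (i) close up into non-contractible cycles, so they leave every larger box. Hence $\Piv(r)\subset\LA(r,R/2)\cap\Piv(R)$ for $2r<R\le50\ell$. Lemma \ref{lem::mixing} and \eqref{eqn::arms_upper} give
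\begin{equation}\label{eqn::p_upper}
p(r)\lesssim(r/R)^{\alpha-\eps}p(R),\qquad 1\le r\le R\le50\ell.
\end{equation}
The next lemma gives a bound in the opposite direction. Its last part also holds far beyond the correlation length.

\begin{lemma}\label{lem::doubling}
There is an absolute constant $B$ such that
\begin{align}
v(r)&\le p(r)&&\text{for }r\le n/8,\label{eqn::vp}\\
p(r)&\lesssim v(4r)&&\text{for }r\le20\ell,\label{eqn::pv}\\
v(R)&\lesssim(R/r)^Bv(r)&&\text{for }2\le r\le R\le n/8.\label{eqn::vv}
\end{align}
\end{lemma}

\begin{proof}
Off $\Piv(r)$, the value of $F$ is determined by $\LG_r$. Since $0\le F\le2$, this gives \eqref{eqn::vp}. As $F$ is integer-valued, comparison with a conditionally independent copy gives
\begin{equation}\label{eqn::L1}
\E\big|F-\E[F\cond\LG_r]\big|\le2v(r).
\end{equation}

For \eqref{eqn::pv}, condition on $\LG_{4r}$ throughout. Let $\LC^{\oplus}$ and $\LC^{\ominus}$ be the events that a strong circuit of the given color surrounds $\Lambda_r$ in $\Lambda_{2r}$. Both have probability at least $c$, by Corollary \ref{cor::rsw} and FKG. Lemma \ref{lem::topology}(ii) and FKG give
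\[\PP[\Piv(r)]\le\E[F_r^{\oplus}]-\E[F_r^{\ominus}]\le\E[F\cond\LC^{\oplus}]-\E[F\cond\LC^{\ominus}]\le\tfrac2c\,\E\big|F-\E[F]\big|.\]
Now average over $\LG_{4r}$ and use \eqref{eqn::L1}.

For \eqref{eqn::vv}, it suffices to treat $R\le3r/2$ and iterate. Define $v(D)$ for any rectangle $D$, by conditioning on the colors outside $D$. Cover $D=\Lambda_R$ by its leftmost and rightmost subrectangles $D_1,D_2$ of width $2r$. The sets $S=D\setminus D_1$ and $T=D\setminus D_2$ are at distance at least $r$.

Condition on the outside of $D$. By Lemma \ref{lem::mixing}, the joint law of the colors in $S$ and $T$ is at least $c$ times the product law. So the correlation between a function of $S$ and a function of $T$ is at most $1-c$. Let $\Pi_S,\Pi_T$ be the two conditional expectations, acting on centered functions. The correlation bound gives $\|\Pi_S+\Pi_T\|\le2-c$. Therefore
\[c\,\Var(F)\le\E[\Var(F\cond S)]+\E[\Var(F\cond T)].\]
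Averaging over the outside of $D$, we obtain $c\,v(D)\le v(D_1)+v(D_2)$. Repeating this in the vertical direction bounds $v(R)$ in terms of four translates of $\Lambda_r$. Translation invariance finishes the proof.
\end{proof}

\subsection{Separation and gluing}

Consider the annulus between $\partial\Lambda_r$ and $\partial\Lambda_{2r}$, and an integer $t\in[5r/4,7r/4]$. Choose one of the two boundary squares as the \emph{starting square}. Reveal the colors on it, and on the side of it away from the annulus.

From each bichromatic edge of the starting square, follow the interface into the annulus, revealing the vertices of the triangles it visits. Stop when it returns to the starting square or first hits $\partial\Lambda_t$. The hitting points on $\partial\Lambda_t$ are called \emph{tips}.

The explored curves divide the region between the starting square and $\partial\Lambda_t$ into pieces. When there are tips, each arc of $\partial\Lambda_t$ between consecutive tips borders exactly one piece, called a \emph{lobe}. Reveal also the colors in all pieces that are not lobes. We call the outcome a \emph{flower}. It is \emph{$\delta$-separated} if its tips are at mutual distance at least $\delta r$.

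The revealed vertices of a lobe form its \emph{petal}. They run along explored curves and along monochromatic stretches of the starting square. So each petal is connected and monochromatic, and the colors of consecutive petals alternate. Both endpoints of an edge crossed by an explored curve are revealed. This has the following consequence.
\begin{quote}
$(\ast)$ A path that stays on the explored side of $\partial\Lambda_t$ can enter or leave the unrevealed part of a lobe only through the petal of that lobe.
\end{quote}
The exploration is adapted, so given the flower, the unrevealed spins form an Ising model with the revealed spins as boundary conditions.

\begin{lemma}\label{lem::separation}
For each $\eta>0$ there are $\delta>0$ and $r_0$ with the following property. For $r_0\le r\le10\ell$ and either starting square, one can choose a deterministic $t$ so that the flower is $\delta$-separated with probability at least $1-\eta$.
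\end{lemma}

\begin{proof}
Call an \emph{arc} a piece of interface that begins on the starting square and runs until it leaves the annulus. Its \emph{depth} is its largest distance from the starting square. Let $N$ be the number of arcs of depth at least $r/4$. We use \eqref{eqn::arms_upper} with exponent $2$.

Cover the square at depth $r/8$ by $O(1/\theta)$ boxes of radius $\theta r$. If $N$ exceeds the number of boxes, then two of these arcs meet the same box. They produce four crossings from that box to distance $r/10$. This has probability $O(\theta^{-1}\theta^2)$. So we can fix $N_0$ with $\PP[N>N_0]\le\eta/3$.

Next take $\rho>0$ small. There are at least $1/(10\rho)$ disjoint intervals $[d,d+2\rho r]$ inside $[r/4,3r/4]$ with $d$ an integer. On $\{N\le N_0\}$, at most $N_0$ of them contain the depth of an arc. If $10\rho N_0\le\eta/3$, we can therefore choose $d$ such that, with probability at least $1-2\eta/3$, no arc has depth in $[d,d+2\rho r]$. Let $\partial\Lambda_t$ be the square at depth $d$.

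On this event, suppose that two tips are within distance $\delta r$. Each tip is reached from the starting square, and its arc then continues to depth greater than $d+2\rho r$. Whether the two tips lie on the same arc or not, this gives four crossings from a box of radius $2\delta r$ on $\partial\Lambda_t$ to distance $\rho r$. By a union bound, the probability is $O(\delta^{-1}(\delta/\rho)^2)$. This is at most $\eta/3$ for small $\delta$.
\end{proof}

We now explore an \emph{inner} flower outward from $\partial\Lambda_r$ to a square $\partial\Lambda_{t'}$ with $t'\in[5r/4,7r/4]$. We also explore an \emph{outer} flower inward from $\partial\Lambda_{8r}$ to a square $\partial\Lambda_t$ with $t\in[5r,7r]$.

\begin{lemma}\label{lem::gluing}
Let $r_0(\delta)\le r\le\ell$, and suppose that both flowers are $\delta$-separated. In each flower, choose four petals whose colors alternate in cyclic order. Given the flowers, with probability at least $c(\delta)>0$ the four inner petals are joined by monochromatic paths to the four outer petals, in a one-to-one manner.
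\end{lemma}

\begin{proof}
Pair the chosen lobes, respecting colors and cyclic order. Each lobe borders an arc of length at least $\delta r$. So we can join the pairs by four tubes lying strictly between $\partial\Lambda_{t'}$ and $\partial\Lambda_t$. We take the tubes to be unions of a bounded number of rectangles, with widths and mutual distances at least $c(\delta)r$. Each tube is attached to straight portions of its two arcs, away from the tips.

Consider a pair of color $\oplus$. Let $Z$ consist of the lattice points of its tube and the unrevealed lattice points of its two lobes. Let $U$ consist of the tube and the two closed annuli $\{r\le|x|\le t'\}$ and $\{t\le|x|\le8r\}$. By $(\ast)$, every neighbor of $Z$ in $U\setminus Z$ belongs to one of the two petals, and hence is $\oplus$. Consequently, given all colors outside $Z$, the spins in $Z$ stochastically dominate the restriction to $Z$ of the Ising model in $U$ with $\ominus$ boundary conditions.

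Under this last measure, Corollary \ref{cor::rsw} and FKG show that the following has probability at least $c(\delta)$: each annulus contains a strong circuit of $\oplus$, and a strong path of $\oplus$ joins the two circuits through the tube. Each circuit crosses an explored curve, so it contains a point outside $Z$. Take a strong path of $\oplus$ in $U$ from such a point on the inner circuit to such a point on the outer circuit. Consider its last visit to the inner annulus outside $Z$, and its next visit to $U\setminus Z$. Between these visits it stays in $Z$, and it runs from a neighbor of the inner petal to a neighbor of the outer petal.

The existence of such a path is an increasing event of the spins in $Z$. Its probability is therefore at least $c(\delta)$, whatever the colors outside $Z$. The same argument applies to $\ominus$. The four sets $Z$ are disjoint, so the four bounds multiply.
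\end{proof}

\subsection{Proof of Proposition \ref{prop::face}}

The upper bound follows from $p_0\le p(1)$ and \eqref{eqn::p_upper}. We prove the lower bound.

First we choose the scale. Put $c_\eps=4^{-4/\eps}$. There is an $r\in[\ell^{1-\eps},\ell/4]$ of the form $2\cdot4^j$ such that
\begin{equation}\label{eqn::goodscale}
q(2r)\ge c_\eps\,q(r/2).
\end{equation}
Otherwise, multiplying the reverse inequalities would give $q(\ell)\lesssim\ell^{-4}$, contradicting \eqref{eqn::arms_lower}. Fix this $r$, and choose $t',t,\delta$ by Lemma \ref{lem::separation}, with $\eta$ small in terms of $\eps$.

Let $\LE_{\rm in}$ be the event that the inner flower is $\delta$-separated, and that the corners of $f_0$ are joined to four petals of alternating colors by revealed monochromatic paths avoiding $f_0$. On $\LQ(2r)$, stop the four arms when they first hit $\partial\Lambda_{t'}$. By $(\ast)$, each ends in a lobe of its own color, so the four lobes are distinct and alternate. The unrevealed portions of the arms can be replaced by paths in the petals. Thus $\LE_{\rm in}$ occurs on $\LQ(2r)$ whenever the flower is $\delta$-separated.

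Separation depends only on the colors in the annulus. By Lemma \ref{lem::mixing} and \eqref{eqn::goodscale},
\[\PP[\LE_{\rm in}]\ge q(2r)-C\eta\,q(r/2)\ge q(2r)/2.\]

Let $\LE_{\rm out}$ be the event that the outer flower is $\delta$-separated and has four petals of alternating colors, such that the two $\oplus$ petals are joined by a revealed path of $\oplus$, and the two $\ominus$ petals by a revealed path of $\ominus$. We have $\Piv(4r)\subset\Piv(t)$. By Lemma \ref{lem::topology}(i) and $(\ast)$, the event $\LE_{\rm out}$ occurs on $\Piv(4r)$ whenever the flower is $\delta$-separated. Lemma \ref{lem::doubling} gives $p(16r)\lesssim v(64r)\lesssim v(4r)\le p(4r)$. Hence, by Lemma \ref{lem::mixing},
\[\PP[\LE_{\rm out}]\ge p(4r)-C\eta\,p(16r)\ge p(4r)/2.\]

On $\LE_{\rm in}\cap\LE_{\rm out}$, the connections of Lemma \ref{lem::gluing} join the two $\oplus$ corners of $f_0$ to each other, and likewise the two $\ominus$ corners, without using $f_0$. By Lemma \ref{lem::topology}(i), $f_0$ is then pivotal. Applying Lemma \ref{lem::mixing} to $\LE_{\rm in}$ and $\LE_{\rm out}$, we obtain
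\[p_0\gtrsim q(2r)\,p(4r)\gtrsim\ell^{-\alpha-\eps}(r/\ell)^Bp(\ell)\ge\ell^{-\alpha-(B+1)\eps}p(\ell).\]
The middle inequality uses \eqref{eqn::arms_lower} and Lemma \ref{lem::doubling}. Since $B$ is absolute and $\eps$ is arbitrary, the proposition follows.\qed

\subsection{Proof of Proposition \ref{prop::spin}}

\begin{lemma}\label{lem::flip}
Let $X$ be an increasing function of the colors. Let $\LC$ be an increasing event that depends only on the open bonds of the bond cluster of $0$. With $\mathcal D=\LC\cap\{\sigma_0=\ominus\}$,
\[\Cov(\sigma_0,X)\ge-\Cov(\one_{\mathcal D},X).\]
Moreover, $\PP[\mathcal D\cond\sigma]$ is a decreasing function of $\sigma$.
\end{lemma}

\begin{proof}
Join each $\oplus$ spin to a ghost vertex with probability $1-e^{-2h}$. Given all bonds, the clusters not joined to the ghost have independent symmetric colors. Let $\mathcal N^{\oplus}$ and $\mathcal N^{\ominus}$ be the events that $\LC$ fails, that $0$ is not connected to the ghost, and that $\sigma_0$ has the indicated color. Let $\mathcal M=\{\sigma_0=\oplus\}\setminus\mathcal N^{\oplus}$. Then
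\[\sigma_0=\one_{\mathcal N^{\oplus}}-\one_{\mathcal N^{\ominus}}+\one_{\mathcal M}-\one_{\mathcal D}.\]
Flipping the cluster of $0$ maps $\mathcal N^{\ominus}$ onto $\mathcal N^{\oplus}$, preserves the measure, and does not decrease $X$. So $\one_{\mathcal N^{\oplus}}-\one_{\mathcal N^{\ominus}}$ has nonnegative covariance with $X$.

The event $\mathcal M$ says that $\sigma_0=\oplus$ and that either $\LC$ occurs or $0$ is connected to the ghost. Its conditional probability given $\sigma$ is increasing, because raising spins only makes more bonds available to a $\oplus$ cluster. By FKG, $\Cov(\one_{\mathcal M},X)\ge0$. The same reasoning shows that $\PP[\mathcal D\cond\sigma]$ is decreasing.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop::spin}, Lower Bound]
Let $\LC$ be the event that open bonds in $\Lambda_{8\ell}$ connect $0$ to an open circuit surrounding $\Lambda_{4\ell}$. The critical FK estimates give $\PP_c[\mathcal D]\gtrsim\ell^{-1/8}$. By Lemma \ref{lem::comparison}, $\PP[\mathcal D]\gtrsim\ell^{-1/8-\eps}$.

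On $\mathcal D$ we have $F=F^{\ominus}_{4\ell}$. By FKG, $\E[F\one_{\mathcal D}]\le\E[F^{\ominus}_{4\ell}]\,\PP[\mathcal D]$. Lemma \ref{lem::flip} now gives
\[\Cov(\sigma_0,F)\ge\PP[\mathcal D]\;\E[F-F^{\ominus}_{4\ell}].\]
Let $\LC^{\oplus}$ be the event that a strong circuit of $\oplus$ surrounds $\Lambda_\ell$ in $\Lambda_{2\ell}$. Then
\[F-F^{\ominus}_{4\ell}\ge(F^{\oplus}_\ell-F^{\ominus}_{4\ell})\one_{\LC^{\oplus}}.\]
Given $\LG_{4\ell}$, both factors on the right are nonnegative and increasing. The first is at least $\one_{\Piv(\ell)}$. FKG and Corollary \ref{cor::rsw} give $\E[F-F^{\ominus}_{4\ell}]\gtrsim p(\ell)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop::spin}, Upper Bound]
By monotonicity and Theorem \ref{thm::dss}, the values of $\E[\sigma_0\cond\LG_r]$ lie in an interval of length $2m(r)$. Hence
\[\Delta_r=\E[\sigma_0\cond\LG_r]-\E[\sigma_0\cond\LG_{2r}]\]
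satisfies $|\Delta_r|\le2m(r)$ and $\E[\Delta_r\cond\LG_{2r}]=0$. By \eqref{eqn::L1},
\[\E[\Delta_rF]=\E\big[\Delta_r\,(F-\E[F\cond\LG_{2r}])\big]\le4m(r)v(2r).\]
We telescope over dyadic $r$, up to the dyadic $r_*\in(n/16,n/8]$:
\[\Cov(\sigma_0,F)\lesssim v(1)+\sum_{r<r_*}m(r)v(2r)+m(r_*).\]
By \eqref{eqn::m}, the last term is $O(ne^{-cn/L})$. We split the remaining terms into three ranges.
\begin{itemize}
\item For $2r\le\ell$, \eqref{eqn::vp} and \eqref{eqn::p_upper} give $v(2r)\lesssim(r/\ell)^2p(\ell)$. These terms, together with $v(1)$, sum to $O(\ell^{-1/8}p(\ell))$.
\item For $\ell/2<r\le L\log^2L$, we use $m(r)\lesssim\ell^{-1/8}$ and $v(2r)\lesssim(r/\ell)^Bp(\ell)$. These terms sum to $O(\ell^{-1/8}(\log L)^{3B+1}p(\ell))$.
\item For $r>L\log^2L$, each term is $O(r^{B+1}e^{-cr/L}p(\ell))$. These terms sum to $O(L^{-1}p(\ell))$.
\end{itemize}
Adding the three contributions proves the bound.
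\end{proof}

\section{Proofs of Theorem \ref{thm::main} and Corollary \ref{cor::density}}\label{sec::proofs}

\begin{proof}[Proof of Theorem \ref{thm::main}]
Fix $\eps\in(0,1/2)$, and fix $\beta$ so that $L$ is large. Write $G_n(h,s)=\E[F]$. By \eqref{eqn::duality} and color symmetry,
\begin{equation}\label{eqn::selfdual}
G_n(0,1/2)=1.
\end{equation}

Now take $s=0$. If $F\ge1$, some vertex is joined to distance $n/8$ by a strong path of $\oplus$. If $F\le1$, then by \eqref{eqn::duality} some vertex is joined to distance $n/8$ by a $\star$-path of $\ominus$. Theorem \ref{thm::higuchi}, Lemma \ref{lem::mixing} and a union bound give
\begin{equation}\label{eqn::limits}
\lim_{n\to\infty}G_n(h,0)=\begin{cases}0&\text{if }h<h_c(\beta),\\2&\text{if }h>h_c(\beta).\end{cases}
\end{equation}

By translation invariance and Russo's formula for the independent centers,
\[\partial_hG_n=n^2\,\Cov(\sigma_0,F),\qquad n^2p_0\le\partial_sG_n\le2n^2p_0.\]
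We apply Propositions \ref{prop::face} and \ref{prop::spin} with $\eps/4$, and eliminate $p(\ell)$. Since $\alpha-1/8=5/2$ and $\ell=L^{1+o(1)}$, we obtain
\begin{equation}\label{eqn::diff}
L^{-5/2-\eps}\,\partial_hG_n-Cn^3e^{-cn/L}\le\partial_sG_n\le L^{-5/2+\eps}\,\partial_hG_n,
\end{equation}
uniformly in the range \eqref{eqn::range}.

For $0<a\le L^{-2}$, consider the segment $(h,s)=(au,(1-u)/2)$ with $u\in[0,1]$. It runs from $(0,1/2)$ to $(a,0)$, and along it
\[\frac{d}{du}G_n=a\,\partial_hG_n-\frac12\,\partial_sG_n.\]
If $a=L^{-5/2+\eps}$, this derivative is nonnegative by \eqref{eqn::diff}. Then \eqref{eqn::selfdual} gives $G_n(a,0)\ge1$, and \eqref{eqn::limits} forces $h_c(\beta)\le a$.

If $a=\frac12L^{-5/2-\eps}$, the derivative is at most $Cn^3e^{-cn/L}$. Then $\limsup_nG_n(a,0)\le1$, and \eqref{eqn::limits} forces $h_c(\beta)\ge a$. Thus
\[\tfrac12L^{-5/2-\eps}\le h_c(\beta)\le L^{-5/2+\eps}\]
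for all large $L$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor::density}]
By Theorem \ref{thm::main}, it suffices to show that $\mu_{\beta,h}[\sigma_0]=hL^{7/4+o(1)}$, uniformly in $0<h\le L^{-2}$. The GHS inequality and the two-point bound give
\[\mu_{\beta,h}[\sigma_0]\le h\sum_x\mu_{\beta,0}[\sigma_0\sigma_x]\le hL^{7/4+o(1)}.\]

For the lower bound, fix a lattice point $x\in\Lambda_\ell$. Apply Lemma \ref{lem::flip} with $X=\sigma_x$, and with $\LC$ the event that open bonds in $\Lambda_{2\ell}$ connect $0$ to $x$. On $\mathcal D$ we have $\sigma_x=-1$, so
\[\Cov(\sigma_0,\sigma_x)\ge\PP[\mathcal D]\,(1+\E[\sigma_x])\ge\PP[\mathcal D]\gtrsim\ell^{-1/4-\eps}.\]
The last step uses the critical FK estimates and Lemma \ref{lem::comparison}. All other covariances are nonnegative by FKG, so $\partial_h\E[\sigma_0]\gtrsim\ell^{7/4-\eps}$. Integrating from $0$ to $h$ and letting $n\to\infty$ completes the proof.
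\end{proof}

\end{document}
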